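\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\outf}{out}
\DeclareMathOperator{\inf0}{in}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\newtheorem*{mtheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{\Large The Splitting Threshold for Random Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Adapting the progressing automata of \cite{Mun22}, we determine how many random relators of length $L$ it takes to destroy every splitting of a group. With at least $\exp(CL^{2/5})$ relators a random group has property FA. With at most $\exp(cL^{2/5})$ relators, and in particular with any fixed number, it is a nontrivial finite graph of finitely generated free groups.
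\end{abstract}

\section{Introduction}

In this article we locate the phase transition for actions of random groups on trees. Fix a set $S$ of $n\geq 2$ generators. A \emph{random group with $N$ relators of length $L$} is $G=\langle S\mid R\rangle$, where $R$ consists of $N$ words drawn independently and uniformly from the cyclically reduced words of length $L$. The number $N\geq1$ may depend on $L$, and a property holds \emph{with overwhelming probability (w.o.p.)} if its probability tends to $1$ as $L\to\infty$. Constant $N$ gives the few-relator model, and $N=\lfloor(2n-1)^{dL}\rfloor$ gives Gromov's model at density $d$ \cite{Gro}. A group has Serre's \emph{property FA} if each of its actions on a tree has a fixed point, that is, if it does not split \cite{Ser}.

On the side of producing splittings, $G$ maps onto $\Z$ when $N<n$, and so it splits. For $N\geq n$ this source dries up. Champetier \cite{Cha} showed that few-relator random groups have Menger curve boundary, which rules out splittings over finite and two-ended subgroups. On the side of forbidding splittings, Pride \cite{Pri} constructed small cancellation groups with property FA, and Dahmani, Guirardel and Przytycki \cite{DGP} proved that random groups have FA w.o.p.\ at every positive density. Their theorem was extended to $\mathbb R$-trees by Jahncke (see \cite{Mun22}), and to $\mathrm{CAT}(0)$ cube complexes of bounded dimension, given enough generators, by Munro \cite{Mun22,Mun23}. For the stronger property (T), Oppenheim \cite{Opp} has recently shown that the threshold is density $\frac14$. All of these theorems about fixed points of random groups assume exponentially many relators. They leave the following open.

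\begin{question}
Does a random group with a fixed number $N\geq n$ of relators have property FA? If not, how many relators are needed?
\end{question}

We answer both parts, the second up to a constant factor in $\log N$.

\begin{mtheorem}
For each $n\geq2$ there are constants $c,C>0$ such that a random group $G$ with $N$ relators of length $L$ satisfies the following w.o.p.
\begin{enumerate}
\item If $N\leq\exp(cL^{2/5})$, then $G$ does not have property FA. Moreover, $G$ splits nontrivially as a finite graph of finitely generated free groups.
\item If $N\geq \exp(CL^{2/5})$, then $G$ has property FA.
\end{enumerate}
\end{mtheorem}

Part 2 follows the strategy of \cite{DGP} and \cite{Mun22}. One builds a family of automata, each accepting many words, so that any action without a fixed point makes all the words accepted by one of them act nontrivially. From \cite{Mun22} we take the means of certifying this: a balanced basepoint, and \emph{progression} through a chain of nested checkpoint halfspaces. At positive density one can afford an automaton which records the action of every block of some length $M$. We cannot. Instead we choose the checkpoints to be quantiles of the distribution of a random word, and we show that $\exp(O(B))$ of them are enough to follow most blocks of length $M\approx B^{3/2}$.

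Part 1 exploits the places where such checkpoints lose track of a word. Informally, these are places where the word lingers at one vertex of the tree for $B$ steps, and they occur at most about once in $B^{3/2}$ letters. When $B$ is larger than $\log N$, what the word reads while lingering occurs nowhere else in $R$, so we may fold the relator there without disturbing the other relators. A random word avoids such places with probability about $\exp(-L/B^{3/2})$. The balance $\log N=B=L/B^{3/2}$ explains the exponent $\frac25$.

Section 2 fixes notation and collects lemmas on trees, graphs and reduced words. In Section 3 we state the key technical theorem on automata and deduce Part 2 from it. That theorem is proved in Section 4. Section 5 gives a deterministic criterion for a presentation to split, and Section 6 verifies the criterion for random relators.

\section{Trees, graphs and words}

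Throughout, $F$ is the free group on $S$, the letters $a,b\in S$ are distinct, and $q=2n-1$. Constants $c_i,C_i>0$ depend only on $n$.

\subsection{Actions on trees}

Trees are simplicial, and we subdivide so that actions have no inversions. An action without a fixed vertex then has only infinite orbits. Removing an open edge from a tree $T$ divides the vertices into two \emph{halfspaces}. Any two halfspaces are nested, or are disjoint, or have disjoint complements. A \emph{direction at a vertex $x$} is a halfspace which does not contain $x$ and is cut off by an edge at $x$.

The next lemma is the choice of basepoint in \cite[Section 4]{Mun22}, for a set which need not be symmetric.

\begin{lemma}\label{lem:balanced}
Let $F$ act on $T$, let $W\subset F$ be finite, and let the vertex $x$ minimize $\sum_{w\in W}d(x,wx)$. Then every direction $\delta$ at $x$ satisfies
\[
|\{w\in W: wx\in\delta\}|+|\{w\in W: w^{-1}x\in\delta\}|\leq |W|.
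\]
\end{lemma}

\begin{proof}
Let $y\in\delta$ be adjacent to $x$. We claim that
\[
d(y,wy)\leq d(x,wx)+2-2\cdot\mathbf 1_{wx\in\delta}-2\cdot\mathbf 1_{w^{-1}x\in\delta}.
\]
If at most one indicator is nonzero, this follows from the triangle inequality. If both are nonzero, the geodesic from $x$ to $wx$ begins with the edge $xy$ and ends with the edge $(wy)(wx)$. These edges are distinct because $w$ is not an inversion, so $d(y,wy)=d(x,wx)-2$. Now sum over $W$ and use minimality.
\end{proof}

\subsection{Graphs}

A graph with directed edges labeled by a basis of a free group $V$ is \emph{folded} if no two edges with the same label share an initial vertex or share a terminal vertex. Reading labels then embeds its fundamental group in $V$ \cite{Sta}.

\begin{lemma}\label{lem:arcs}
Let $V_1$ be a free group, let $H\leq V_1$, and let $X$ be a finite set of new letters. Let $Y\subset V_1*F_X$ be a set of words of the forms $vxv'$ and $vxv''x'v'$, with $x,x'\in X$ and $v,v',v''\in V_1-H$. Suppose each letter of $X$ occurs exactly once in the words of $Y$ taken together. Then the subgroup $E=\langle H,X,Y\rangle$ is the free product $H*F_X*F_Y$, and $E\cap V_1=H$.
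\end{lemma}

\begin{proof}
Start with the Schreier graph of the right cosets of $H$ in $V_1$, based at $H$. Attach a loop labeled $x$ at the basepoint for each $x\in X$. For each word of $Y$, attach a new arc from $Hv$ to $Hv'^{-1}$ labeled by $x$ or by $xv''x'$, with $v''$ reduced. Each $x$ labels exactly two edges, namely a loop at the basepoint and an edge which misses the basepoint. The new edges with labels in $V_1$ meet the old graph only through $X$-edges. So the graph is folded. Its fundamental group is $H*F_X*F_Y$, and a loop at the basepoint with labels in $V_1$ stays in the Schreier graph.
\end{proof}

\subsection{Reduced words}

Let $\Omega_r$ be the set of reduced words of length $r$, so $|\Omega_r|=2nq^{r-1}$. In a uniform element of $\Omega_r$, each letter after the first is uniform among the $q$ letters allowed by its predecessor. We will use two consequences. Given a prefix, the law of the remaining word is at most $\frac43$ times the uniform law. Also, at least $\frac23$ of $\Omega_L$ is cyclically reduced, so conditioning on this multiplies probabilities by at most $\frac32$.

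The following is a nonbacktracking version of the standard heat kernel bound for infinite graphs. The estimate of the spectral measure is as in \cite{LOG}.

\begin{lemma}\label{lem:spread}
Suppose $F$ acts on a set with all orbits infinite. If $u\in\Omega_B$ is uniform, then $\Prob(uv=v')\leq C_1B^{-1/2}$ for all points $v,v'$.
\end{lemma}

\begin{proof}
Let $\Phi_r$ be the operator on $\ell^2$ of the set which averages over $\Omega_r$, and let $\mu_v$ be the spectral measure of $\Phi_1$ at the indicator $\mathbf 1_v$. Let $f$ be the spectral projection of $\mathbf 1_v$ to $[1-\varepsilon,1]$ or to $[-1,-1+\varepsilon]$, so that $f(v)=\|f\|^2$. Since $\langle\Phi_1|f|,|f|\rangle\geq(1-\varepsilon)\|f\|^2$, the sum of the squared differences of $|f|$ over the edges of the Schreier graph is at most $2n\varepsilon\|f\|^2$. Choose an infinite simple path $v=v_0,v_1,\ldots$ in that graph. By Cauchy--Schwarz,
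\[
\|f\|^4=f(v)^2\leq\sum_i|f(v_i)^2-f(v_{i+1})^2|\leq2\sqrt{2n\varepsilon}\,\|f\|^2 .
\]
Thus $\mu_v\{|\lambda|\geq1-\varepsilon\}\leq4\sqrt{2n\varepsilon}$. Integrating gives $\int|\lambda|^{B-1}d\mu_v=O(B^{-1/2})$.

For $r\geq1$ we have $2n\Phi_1\Phi_r=q\Phi_{r+1}+\Phi_{r-1}$, so $\Phi_r=f_r(\Phi_1)$ for a polynomial $f_r$. Fix $\lambda\in[-1,1]$, and let $\zeta_1,\zeta_2$ be the roots of $q\zeta^2-2n\lambda\zeta+1$, with $|\zeta_1|\geq|\zeta_2|$. Solving the recursion gives
\[
f_r(\lambda)=\zeta_2^r+(\lambda-\zeta_2)\sum_{i=0}^{r-1}\zeta_1^i\zeta_2^{r-1-i}.
\]
Put $\rho=\max(|\lambda|,q^{-1/4})$. Then $|\zeta_2|\leq q^{-1/2}\leq q^{-1/4}\rho$. If the roots are not real, then $|\zeta_1|=q^{-1/2}$. If they are real, then $2n|\lambda|=q|\zeta_1|+|\zeta_1|^{-1}$ with $|\zeta_1|\geq q^{-1/2}$, which forces $|\zeta_1|\leq1$ and hence $|\zeta_1|\leq|\lambda|$. In both cases $|\zeta_1|\leq\rho$, so $|f_r(\lambda)|=O(\rho^{r-1})$. Therefore $\int|f_B|\,d\mu_v=O(B^{-1/2})$, with a constant depending only on $n$. Finally,
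\[
\Prob(uv=v')=\langle \Phi_B\mathbf 1_v,\mathbf 1_{v'}\rangle\leq\Big(\int|f_B|\,d\mu_v\int|f_B|\,d\mu_{v'}\Big)^{1/2}.\qedhere
\]
\end{proof}

\section{Large languages and automata}

For $M\geq3$, a \emph{block} is a word in $\Omega_M$ which begins and ends with $a$. Let $W$ be the set of blocks. Then $|W|\geq q^{M-3}$, and any product of blocks is cyclically reduced.

\begin{definition}
An \emph{automaton} is a nonempty directed graph whose vertices are blocks. It is \emph{large} if each vertex has arrows to at least $|W|/6$ vertices. Given an action of $F$ on a tree, the automaton is \emph{progressing at $x$} if each of its vertices moves $x$, and for each arrow $w\to w'$ the points $w^{-1}x$ and $w'x$ lie in different directions at $x$.
\end{definition}

\begin{lemma}\label{lem:progress}
If $w_1\to\cdots\to w_k$ is a path in an automaton progressing at $x$, then $w_1\cdots w_kx\neq x$.
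\end{lemma}

\begin{proof}
The geodesics $[x,w_1x]$, $[w_1x,w_1w_2x],\ldots$ are nondegenerate, and their concatenation does not backtrack.
\end{proof}

Our key technical theorem bounds the number of automata needed to cover all actions. The point is that the bound is governed by $B$ rather than by $M$.

\begin{theorem}\label{thm:automata}
There is $K=K(n)\geq1$ such that the following holds when $B$ is large and $2B\leq M\leq B^{3/2}/K$. There is a family of at most $2^{q^{19B}}$ large automata such that, for every action of $F$ on a tree without a fixed vertex, some member of the family is progressing at some vertex.
\end{theorem}

We can immediately deduce the second half of the Main Theorem. The use of two relators to absorb the remainder of $L$ modulo $M$ comes from \cite{DGP}.

\begin{corollary}\label{cor:FA}
There is $C=C(n)$ such that $G$ has property FA w.o.p.\ if $N\geq\exp(CL^{2/5})$.
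\end{corollary}

\begin{proof}
Put $B=\lceil L^{2/5}\rceil$, $k=\lceil KL^{2/5}\rceil$ and $M=\lfloor L/k\rfloor$. Then $L=kM+P$ with $0\leq P<k$, and Theorem~\ref{thm:automata} applies for large $L$. Choose $C$ so that $N\geq q^{6k+20B}$.

For each automaton in the family, each of its vertices $w_0$, and each sign, consider the language
\[
\{\,b^{\pm P}w_1\cdots w_k\ :\ w_0\to w_1\to\cdots\to w_k\,\}.
\]
It consists of at least $(|W|/6)^k\geq q^{L-P-5k}$ cyclically reduced words of length $L$. Since $|\Omega_L|\leq q^{L+1}$, a random relator lies in it with probability at least $q^{-6k}$. So $R$ misses it with probability at most $\exp(-q^{20B})$. There are at most $2q^M2^{q^{19B}}$ such languages, so w.o.p.\ $R$ meets all of them.

Suppose this happens and $G$ acts on a tree without a fixed vertex. Take a progressing automaton in the family and a vertex $w_0$ of it. We find a relator $b^Pw_1\cdots w_k$ from a path starting at $w_0$, and then a relator $b^{-P}w_{k+1}\cdots w_{2k}$ from a path starting at $w_k$. Then $w_1\cdots w_{2k}=1$ in $G$, which contradicts Lemma~\ref{lem:progress}.
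\end{proof}

\section{Progressing in trees}

In this section $F$ acts on a tree $T$ without a fixed vertex, and $x$ is a vertex. Let $\nu_r$ be the law of $wx$ for $w$ uniform in $\Omega_r$. We fix a large integer $B$ and put $\eta=|\Omega_B|^{-2}$.

\begin{definition}
Let $\nu$ be a finitely supported probability measure on the vertices of $T$, and let $0<\theta\leq\frac12$. The \emph{star} $\St_{\nu,\theta}(v)$ consists of the vertex $v$ together with all directions at $v$ of measure less than $\theta$.
\end{definition}

A star may contain too many directions for an automaton to name. The next lemma shows that a random word seldom ends in a given star.

\begin{lemma}\label{lem:star}
For all $r\geq B$ and all vertices $v$, we have $\nu_r(\St_{\nu_r,\eta}(v))\leq C_2B^{-1/2}$.
\end{lemma}

\begin{proof}
Put $\theta=|\Omega_B|^{-1}$. Write a uniform word in $\Omega_r$ as $uw'$ with $u\in\Omega_B$. The law of $w'x$ given $u$ depends only on the last letter $s$ of $u$, and we call it $\nu^s$. For any halfspace $\delta$ we have $\nu_r(\delta)\geq\theta\,\nu^s(u^{-1}\delta)$. Since $\eta=\theta^2$, it follows that
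\[
u^{-1}\St_{\nu_r,\eta}(v)\subset\St_{\nu^s,\theta}(u^{-1}v).
\]
Write $m_s(y)=\nu^s(\St_{\nu^s,\theta}(y))$. Let $Z_s$ be the set of vertices at which every direction has $\nu^s$-measure at most $1-\theta$. If $y\notin Z_s$, then $m_s(y)<\theta$.

The stars of distinct vertices $y,y'\in Z_s$ are disjoint. Indeed, let $\delta$ be the direction at $y$ containing $y'$, and $\delta'$ the direction at $y'$ containing $y$. Each contains the complement of the other, so each has measure at least $\theta$. The two stars therefore lie in the disjoint sets $T-\delta$ and $T-\delta'$.

Thus $\sum_{y\in Z_s}m_s(y)\leq1$, and Lemma~\ref{lem:spread} gives
\[
\nu_r(\St_{\nu_r,\eta}(v))\leq\theta+\sum_s\sum_{y\in Z_s}\Prob(u^{-1}v=y)\,m_s(y)\leq\theta+2nC_1B^{-1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:round}
Let $\nu$ be a finitely supported probability measure on the vertices, and let $0<\tau\leq\frac12$. There is a family $\mathcal H$ of at most $2\tau^{-2}$ halfspaces such that every halfspace $g$ with $\tau\leq\nu(g)\leq1-\tau$ contains some $h\in\mathcal H$ with $\nu(g-h)<\tau$.
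\end{lemma}

\begin{proof}
There are finitely many such $g$. Sort them into at most $\tau^{-1}$ classes by the value of $\lfloor\nu(g)/\tau\rfloor$, and let $\mathcal H$ consist of the members which are minimal under inclusion in their class. No two minimal members of a class are nested. So those not containing $x$ are pairwise disjoint, and those containing $x$ have pairwise disjoint complements. There are at most $\tau^{-1}$ of each kind.
\end{proof}

\begin{definition}
Let $2B\leq M\leq B^{3/2}$ and $m=\lfloor M/B\rfloor$. Let $\mathcal H_0$ be the set of directions at $x$ of $\nu_M$-measure at least $\eta$. For $1\leq j<m$, let $\mathcal H_j$ be the family given by Lemma~\ref{lem:round} for $\nu_{M-jB}$ and $\tau=\eta^2$. We call the members of these families \emph{checkpoints}.

Write $w\in\Omega_M$ as $u_1\cdots u_m$, where $|u_j|=B$ for $j<m$. We say $w$ is \emph{tracked from $h_0\in\mathcal H_0$} if there are $h_j\in\mathcal H_j$ with
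\[
h_0\supset u_1h_1,\quad h_1\supset u_2h_2,\quad\ldots,\quad h_{m-2}\supset u_{m-1}h_{m-1},\quad h_{m-1}\ni u_mx.
\]
\end{definition}

If $w$ is tracked from $h_0$, then $wx\in h_0$. In particular $w$ moves $x$, and $h_0$ is unique.

\begin{proposition}\label{prop:track}
The proportion of words in $\Omega_M$ which are not tracked is at most $C_3M/B^{3/2}$.
\end{proposition}

\begin{proof}
Put $\mathcal G_0=\mathcal H_0$. We construct families $\mathcal G_j\subset\mathcal H_j$ of at most $(j+1)/\eta$ pairwise disjoint halfspaces, depending only on $u_1,\ldots,u_j$. Writing $U_j$ for the union of $\mathcal G_j$, we require that $u_j$ carries each member of $\mathcal G_j$ into a member of $\mathcal G_{j-1}$, and that
\begin{equation}\label{eq:loss}
\nu_{M-jB}\big(u_j^{-1}U_{j-1}-U_j\big)\leq(C_2+1)B^{-1/2}.
\end{equation}

Let $\nu=\nu_{M-jB}$, and start with the disjoint family $u_j^{-1}\mathcal G_{j-1}$. At most one member $g$ has $\nu(g)>1-\eta$. If there is one, choose a halfspace $g'\supset T-g$ which is maximal subject to $\nu(g')<\eta$. This is possible because a strictly increasing sequence of halfspaces exhausts $T$. The halfspace $g'$ is a direction at some vertex $v$. Every other direction at $v$ is contained in $g$, and has measure at most $1-\eta$ by the maximality of $g'$. Replace $g$ by the directions at $v$ of measure at least $\eta$. This adds at most $1/\eta$ members. The part of $g$ which is lost lies in $\St_{\nu,\eta}(v)$, so it has measure at most $C_2B^{-1/2}$ by Lemma~\ref{lem:star}.

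All members now have measure at most $1-\eta$. Discard those of measure less than $\tau$, and shrink each of the others to a checkpoint using Lemma~\ref{lem:round}. The result is $\mathcal G_j$. This step loses measure at most $(j+1)\tau/\eta\leq m\eta\leq B^{-1/2}$, which proves \eqref{eq:loss}.

Now let $w$ be uniform, and put $x_j=u_{j+1}\cdots u_mx$. By Lemma~\ref{lem:star}, $\Prob(x_0\notin U_0)\leq C_2B^{-1/2}$. Given $u_1,\ldots,u_j$, the law of $x_j$ is at most $\frac43\nu_{M-jB}$. Since $x_{j-1}=u_jx_j$, the estimate \eqref{eq:loss} gives
\[
\Prob(x_{j-1}\in U_{j-1},\ x_j\notin U_j)\leq\tfrac43(C_2+1)B^{-1/2}.
\]
Summing over $j$, we have $x_{m-1}\in U_{m-1}$ outside an event of probability at most $2(C_2+1)mB^{-1/2}$. If $x_{m-1}$ lies in $h_{m-1}\in\mathcal G_{m-1}$, then following the inclusions back to $\mathcal G_0$ shows that $w$ is tracked.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:automata}]
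Put $K=\max(1,12q^4C_3)$. Given an action, choose $x$ as in Lemma~\ref{lem:balanced} for the set $W$ of blocks. Call a block $w$ \emph{readable} if both $w$ and $w^{-1}$ are tracked. Since $|\Omega_M|\leq q^4|W|$, Proposition~\ref{prop:track} shows that at most $|W|/6$ blocks are unreadable.

Call a direction $\delta_*$ at $x$ \emph{dominant} if $wx\in\delta_*$ for more than $\frac23|W|$ blocks $w$. There is at most one such direction. If it exists, then $w^{-1}x\in\delta_*$ for fewer than $\frac13|W|$ blocks, by Lemma~\ref{lem:balanced}. Let the vertices of $\Sigma$ be the readable blocks $w$ for which $w^{-1}x$ is not in a dominant direction. At least half of the blocks qualify. Draw an arrow $w\to w'$ whenever $w^{-1}$ and $w'$ are tracked from different members of $\mathcal H_0$. Then $\Sigma$ is progressing at $x$.

To see that $\Sigma$ is large, let $w$ be a vertex, and let $\delta$ be the direction containing $w^{-1}x$. If there is no dominant direction, at most $\frac23|W|$ blocks $w'$ have $w'x\in\delta$. If there is one, then $\delta\neq\delta_*$. So fewer than $\frac13|W|$ blocks have $w'x\in\delta$, and fewer than $\frac13|W|$ have $w'^{-1}x\in\delta_*$. In either case, removing these blocks and the unreadable ones leaves at least $|W|/6$ blocks, and $w$ has an arrow to each of them.

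It remains to count the automata which arise. Number the members of each $\mathcal H_j$ by integers up to $Q=2\eta^{-4}=2|\Omega_B|^8$. Which words are tracked from which number is determined by the truth values of the statements $h\supset u_jh'$ and $h\ni u_mx$. For large $B$ there are at most
\[
mQ^2|\Omega_B|+Q|\Omega_{2B}|\leq q^{18B}
\]
such statements. The automaton $\Sigma$ is determined by their truth values and by the number of the dominant direction, if $\mathcal H_0$ contains one. So there are at most $(Q+1)2^{q^{18B}}\leq2^{q^{19B}}$ possibilities.
\end{proof}

\section{Peaks and splittings}

We turn to the first half of the Main Theorem. This section involves no probability. We begin with a version of the Magnus--Moldavanskii rewriting of a relator \cite[Section IV.5]{LS} in which the subscripts are confined to a window.

Fix an even integer $\ell\geq4$. Let $S_0=S-\{a\}$, and let $\chi\colon F\to\Z$ be the exponent sum of $a$. For $s\in S_0$ put $s_i=a^isa^{-i}$. These elements freely generate $\ker\chi$. Define
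\[
V_0=\langle s_i: -\ell\leq i\leq0\rangle,\qquad A^-=\langle s_i:-\ell\leq i<0\rangle,\qquad A^+=\langle s_i:-\ell< i\leq0\rangle,
\]
where $s$ ranges over $S_0$. Then $F=\langle V_0,a\mid as_ia^{-1}=s_{i+1},\ -\ell\leq i<0\rangle$.

\begin{definition}\label{def:window}
Let $t_1t_2\cdots$ be a reduced word, and let $z_0\in\{-\ell,\ldots,0\}$. We define \emph{positions} $z_i$ and numbers $p_i$. If $z_{i-1}+\chi(t_i)\in[-\ell,0]$, put $z_i=z_{i-1}+\chi(t_i)$ and $p_i=0$. Otherwise put $z_i=z_{i-1}$ and $p_i=\chi(t_i)$. We call $i$ an \emph{up-push} if $p_i=1$, and a \emph{down-push} if $p_i=-1$.
\end{definition}

We have $a^{z_{i-1}}t_i=e_ia^{z_i}$, where $e_i=s_{z_i}^{\pm1}$ if $t_i=s^{\pm1}$ with $s\in S_0$, and $e_i=a^{p_i}$ otherwise. For a relator $r=t_1\cdots t_L$, the map $z_0\mapsto z_L$ is nondecreasing, so it has a fixed point. Choose such a $z_0$, and regard $r$ as a cyclic word. If there is at least one push, then $r$ is conjugate to
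\begin{equation}\label{eq:form}
a^{\epsilon_1}u_1a^{\epsilon_2}u_2\cdots a^{\epsilon_m}u_m .
\end{equation}
Here the $\epsilon_j=\pm1$ record the pushes, and the \emph{syllable} $u_j\in V_0$ is the product of the $e_i$ between two consecutive pushes.

A syllable is a \emph{peak} if it lies between an up-push and a down-push, in that order. It is a \emph{valley} if it lies between a down-push and an up-push. The letter of $r$ following the up-push of a peak is neither $a^{-1}$ nor $a$, so it is in $S_0^{\pm1}$, and it is read at position $0$. The \emph{crest} of the peak is the subword of $r$ which runs from that letter to the last letter in $S_0^{\pm1}$ read at position $0$ before the down-push.

\begin{lemma}\label{lem:syllables}
A peak with crest $\hat u$ lies in $\hat uA^-$. A valley does not lie in $A^+$.
\end{lemma}

\begin{proof}
The crest begins and ends at position $0$ and contains no push, so it equals the product of its $e_i$. The remaining nontrivial $e_i$ in the peak have negative subscripts. This proves the first claim.

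Within a syllable, consecutive letters $s_i^{\pm1}$ and $\tilde s_j^{\pm1}$ come from a subword $s^{\pm1}a^{j-i}\tilde s^{\pm1}$ of $r$. Since $r$ is cyclically reduced, each syllable is a reduced word in the basis of $V_0$. A valley begins with a letter of subscript $-\ell$, so it is not in $A^+$.
\end{proof}

\begin{definition}
Let $D\geq1$. We say $R$ is \emph{$D$-sparse} if no two disjoint subwords of length $D$ of the cyclic words in $R$ are equal or mutually inverse. Subwords of different members of the tuple $R$ count as disjoint. A \emph{$D$-tripod} in a relator is a choice of $z_0=z_L$ and of three peaks with crests of length at least $3D$, such that each of the three arcs between these peaks contains fewer than half of the pushes.
\end{definition}

For the rest of this section, $R$ is $D$-sparse and a $D$-tripod has been chosen in each relator. We call the chosen peaks \emph{marked}.

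\begin{lemma}\label{lem:free}
The marked peaks and the basis of $A^-$ freely generate a subgroup $H^-\leq V_0$ which contains no unmarked peak.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:syllables}, we may replace each peak by its crest. As reduced words in $F$, the nontrivial elements of $A^-$ begin with $a^{-1}$ and end with $a$, while crests begin and end in $S_0^{\pm1}$. So there is no cancellation between the two. By sparseness, fewer than $D$ letters cancel from each side in a product $\hat u^{\pm1}\hat v^{\pm1}$ of marked crests, unless it is formally trivial. For $\hat u=\hat v$ this uses that the first and last $D$ letters of $\hat u$ are disjoint.

Hence in any formally reduced product, at least $D$ consecutive letters of every marked crest survive. This proves freeness. It also shows that every element of $H^--A^-$ contains a subword of length $D$ of a marked crest or of its inverse. An unmarked crest is not in $A^-$, and by sparseness it contains no such subword.
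\end{proof}

We now fold each relator onto a tripod whose tips are its marked peaks. The new generators below are chords across the relator, and together they form a track in the sense of Dunwoody \cite{Dun}. Since $\chi$ need not vanish on $R$, we must be able to pair $a$ with $a$ as well as with $a^{-1}$. For this reason we express $a$ in terms of an involution.

\begin{proposition}\label{prop:amalgam}
There are finitely generated free groups $E\leq V$, and an involution $\sigma$ permuting a basis of $E$ without fixed points, such that
\[
G*\Z*\langle\sigma\mid\sigma^2\rangle\ \cong\ V*_E(E\rtimes\langle\sigma\rangle).
\]
The element $a$ is hyperbolic on the Bass--Serre tree of this amalgam.
\end{proposition}

\begin{proof}
\textbf{Step 1: an involution.} Let $V_1$ be the free group on the basis of $V_0$, two new letters $\alpha,\beta$, and new letters $s_i'$ for $s\in S_0$ and $-\ell\leq i<0$.  Let $\Gamma_0$ be generated by $V_1$ and $\sigma$, subject to $\sigma^2=1$ and
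\begin{equation}\label{eq:core}
\sigma(\alpha s_i\alpha^{-1})\sigma=s_i',\qquad\sigma(\beta s_i'\beta^{-1})\sigma=s_{i+1}\qquad(s\in S_0,\ -\ell\leq i<0).
\end{equation}
Eliminate the $s_i'$, and replace the generator $\alpha$ by $a=\sigma\beta\sigma\alpha$. The remaining relations of \eqref{eq:core} become $as_ia^{-1}=s_{i+1}$. Thus $\Gamma_0=F*\langle\beta\rangle*\langle\sigma\mid\sigma^2\rangle$.

Substituting for $a$ in \eqref{eq:form} turns each relator into a cyclic word $\sigma v_1\sigma v_2\cdots\sigma v_{2m}$, with two letters $\sigma$ for each push. Each \emph{term} $v_j\in V_1$ has one of the forms
\[
\beta^{\pm1},\qquad \alpha u,\qquad u\alpha^{-1},\qquad \alpha u\alpha^{-1}\ \text{ ($u$ a peak)},\qquad u\ \text{ ($u$ a valley)},
\]
where $u$ is a syllable. A term is \emph{marked} if it comes from a marked peak.

Let $A'=\langle s_i'\rangle$. The subgroups $V_0$, $\alpha V_0\alpha^{-1}$, $A'$ and $\beta A'\beta^{-1}$ generate their free product in $V_1$. That free product contains
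\[
H=A^+*\alpha H^-\alpha^{-1}*A'*\beta A'\beta^{-1}.
\]
By Lemma~\ref{lem:free}, the marked terms and the elements $\alpha s_i\alpha^{-1}$, $s_i'$, $\beta s_i'\beta^{-1}$, $s_{i+1}$ of \eqref{eq:core} form a basis of $H$.

No unmarked term lies in $H$. For the first three forms, this is because the exponent sums of $\alpha$ and $\beta$ vanish on $H$. For the last two, it follows from Lemmas~\ref{lem:syllables} and~\ref{lem:free}, since $H\cap V_0=A^+$ and $H\cap\alpha V_0\alpha^{-1}=\alpha H^-\alpha^{-1}$.

\textbf{Step 2: chords.} Fix a relator, with marked terms $y_{1,1},y_{2,1},y_{3,1}$ in cyclic order. The numbers of letters $\sigma$ on the three arcs between these terms are even and satisfy the strict triangle inequalities. So they equal $l_1+l_2$, $l_2+l_3$ and $l_3+l_1$ for positive integers $l_j$. The relator is therefore conjugate to $\Lambda_1w_1\Lambda_2w_2\Lambda_3w_3$, where
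\[
\Lambda_j=\sigma v_{j,l_j-1}\,\sigma\cdots v_{j,1}\,\sigma\,y_{j,1}\,\sigma\,v'_{j,1}\cdots\sigma\,v'_{j,l_j-1}\,\sigma
\]
and all the $v_{j,i}$, $v'_{j,i}$ and $w_j$ are unmarked terms.

Introduce new letters $x_{j,i}$ for $1\leq i\leq l_j$ and $(j,i)\neq(3,l_3)$. Define the words
\[
y_{j,i+1}=v_{j,i}\,x_{j,i}\,v'_{j,i}\quad(1\leq i<l_j),\qquad x_{3,l_3}=(w_3\,x_{1,l_1}\,w_1\,x_{2,l_2}\,w_2)^{-1},
\]
and impose the relations
\begin{equation}\label{eq:chords}
\sigma y_{j,i}\sigma=x_{j,i}\qquad(j=1,2,3,\ 1\leq i\leq l_j).
\end{equation}
All of these except the one indexed by $(3,l_3)$ merely define the new letters, one after another. Given those, the last relation says that $\Lambda_3=(w_3\Lambda_1w_1\Lambda_2w_2)^{-1}$, which is the relator.

Do this for every relator, using disjoint sets of new letters, and let $X$ be the set of all of them. Let $V=V_1*F_X$. Let $\Gamma$ be generated by $V$ and $\sigma$, subject to $\sigma^2=1$, \eqref{eq:core} and \eqref{eq:chords}. We have shown that $\Gamma\cong G*\langle\beta\rangle*\langle\sigma\mid\sigma^2\rangle$.

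\textbf{Step 3: the amalgam.} Let $Y$ consist of the words $y_{j,i}$ with $i\geq2$ and the words $x_{3,l_3}^{-1}$, taken over all relators. Each letter of $X$ occurs exactly once in $Y$, and the unmarked terms are not in $H$. By Lemma~\ref{lem:arcs}, $E=\langle H,X,Y\rangle$ equals $H*F_X*F_Y$, and $E\cap V_1=H$.

So the elements of $V$ appearing on the two sides of the relations \eqref{eq:core} and \eqref{eq:chords} form a basis of $E$, and each appears in exactly one relation. These relations say that $\sigma$ exchanges the basis elements in pairs. Hence the presentation of $\Gamma$ is that of $V*_E(E\rtimes\langle\sigma\rangle)$.

Finally, $\alpha,\beta\notin H$, so $\alpha,\beta\notin E$. Thus $a=\sigma\beta\sigma\alpha$ is cyclically reduced of length four in the amalgam, and it is hyperbolic.
\end{proof}

\begin{corollary}\label{cor:split}
If $R$ is $D$-sparse and every relator has a $D$-tripod, then $G$ splits nontrivially as a finite graph of finitely generated free groups.
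\end{corollary}

\begin{proof}
Restrict the action on the Bass--Serre tree to $G$. Since $a$ is hyperbolic and $G$ is finitely generated, there is no fixed point, and the minimal invariant subtree has finite quotient.

Each stabilizer has the form $G\cap Q$, where $Q$ is a conjugate of $V$, $E$ or $E\rtimes\langle\sigma\rangle$. Since $G$ is a free factor of $\Gamma$, the Kurosh subgroup theorem shows that $G\cap Q$ is a free factor of $Q$. It is therefore finitely generated, and in the first two cases it is free. The group $E\rtimes\langle\sigma\rangle$ is the free product of a free group with $\langle\sigma\rangle$, and $G$ contains no conjugate of $\sigma$. So $G\cap Q$ is free in the third case too.
\end{proof}

\section{Long peaks in random words}

We now fix
\[
\ell=2\lceil L^{1/5}\rceil,\qquad D=\lfloor\ell^2/300\rfloor,
\]
with $L$ large. Call a peak \emph{long} if its crest has length at least $3D$. Let $t_1t_2\cdots$ be an infinite random reduced word, and apply Definition~\ref{def:window} with a fixed $z_0$. Peaks and crests are defined as before.

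Put $\Delta_i=\chi(t_i)$, $\Delta_0=0$ and $\kappa=1/(q-1)\leq\frac12$. The conditional mean of $\Delta_{i+1}$ given the past is $\Delta_i/q$. Hence $\chi(t_1\cdots t_i)+\kappa\Delta_i$ is a martingale. Its increments $\xi_i=(1+\kappa)\Delta_i-\kappa\Delta_{i-1}$ are bounded by $2$.

\begin{lemma}\label{lem:pushes}
There is $\gamma=\gamma(n)>0$ such that, with probability at least $1-\exp(-c_1L/\ell^2)$, every $t\leq L$ satisfies
\[
\Big|\sum_{i\leq t}|p_i|-\frac{\gamma t}{\ell}\Big|\leq\frac{\gamma L}{100\ell}\qquad\text{and}\qquad\Big|\sum_{i\leq t}p_i\Big|\leq\frac{\gamma L}{100\ell}.
\]
\end{lemma}

\begin{proof}
Put $Y_i=z_i+\ell/2+\kappa\Delta_i$. Then $|Y_i|\leq\ell$ and $Y_i+p_i=Y_{i-1}+\xi_i$. At a push we have $Y_i=p_i(\ell/2+\kappa)$. Summing the identity, and summing its square, gives
\begin{align*}
\sum_{i\leq t}p_i&=\sum_{i\leq t}\xi_i+Y_0-Y_t,\\
(\ell+1+2\kappa)\sum_{i\leq t}|p_i|&=\sum_{i\leq t}\xi_i^2+2\sum_{i\leq t}Y_{i-1}\xi_i+Y_0^2-Y_t^2.
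\end{align*}

The pairs $(t_{i-1},t_i)$ form an irreducible finite Markov chain. Let $\gamma>0$ be the stationary mean of $\xi_i^2$, and fix $\varepsilon=\gamma/1000$. By the large deviation bound for finite Markov chains, $|\sum_{i\leq t}\xi_i^2-\gamma t|\leq\varepsilon L$ for all $t\leq L$, except with probability exponentially small in $L$. The martingales $\sum Y_{i-1}\xi_i$ and $\ell\sum\xi_i$ have increments bounded by $2\ell$. By Azuma's inequality, both are at most $\varepsilon L$ in absolute value up to time $L$, except with probability $4\exp(-\varepsilon^2L/8\ell^2)$. Since $\ell^2=o(L)$ and $\ell\to\infty$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:long}
Given the word up to an up-push, the next syllable is a long peak with probability at least $c_2/\ell^2$.
\end{lemma}

\begin{proof}
Regard a down-push as reaching position $-\ell-1$. Suppose the last letter read is $a^{-1}$ and the position is $z$, where $-\ell-1\leq z_-<z<z_+\leq0$. By optional stopping, the position reaches $z_+$ before $z_-$ with probability
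\[
\frac{z-z_-}{z_+-z_-+2\kappa}.
\]
Consider the following successive events after the up-push, with their conditional probabilities.
\begin{enumerate}
\item The next two letters are a letter of $S_0^{\pm1}$ and then $a^{-1}$. This has probability $(q-1)/q^2$.
\item The position moves from $-1$ to $-\ell/2$ before returning to $0$. This has probability at least $2/\ell$.
\item The position returns to $0$ before reaching $-\ell$, and it takes more than $3D$ steps to do so. The return has probability at least $\frac13$. By Kolmogorov's inequality, the martingale moves by $\ell/2$ within $3D$ steps with probability at most $48D/\ell^2\leq0.16$. So this event has probability at least $\frac16$.
\item The next two letters are again a letter of $S_0^{\pm1}$ and then $a^{-1}$. This has probability $(q-1)/q^2$.
\item A down-push occurs before the position returns to $0$. This has probability at least $1/(\ell+1)$.
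\end{enumerate}
If all five occur, the syllable is a peak whose crest contains the whole of stage 3.
\end{proof}

\begin{lemma}\label{lem:tripod}
A random relator has a $D$-tripod with probability at least $1-\exp(-c_3L^{2/5})$.
\end{lemma}

\begin{proof}
We first work with the infinite word and a fixed $z_0$. Consider the time intervals
\[
(0,\tfrac1{12}L],\qquad(\tfrac13L,\tfrac5{12}L],\qquad(\tfrac23L,\tfrac34L].
\]
If the estimates of Lemma~\ref{lem:pushes} hold, each interval contains at least $\gamma L/50\ell$ up-pushes. The syllable following an up-push is complete by the time of the next up-push. So by Lemma~\ref{lem:long}, the probability that none of the first $\lfloor\gamma L/60\ell\rfloor$ up-pushes after a given time begins a long peak is at most $\exp(-c_4L/\ell^3)$.

Hence, except with probability $\exp(-c_1L/\ell^2)+3\exp(-c_4L/\ell^3)$, the estimates hold and each of the three intervals contains a long peak. This is an event about $t_1\cdots t_L$. Taking a union bound over the $\ell+1$ values of $z_0$, and conditioning on $t_1\cdots t_L$ being cyclically reduced, multiplies the failure probability by at most $\frac32(\ell+1)$. Since $L/\ell^3\sim L^{2/5}/8$, the result is at most $\exp(-c_3L^{2/5})$.

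Outside this event, take $z_0$ with $z_L=z_0$, and choose a long peak in each interval. The up-pushes of these peaks cut the cyclic word into three arcs of length at most $\frac5{12}L$. Each arc contains at most $(\frac5{12}+\frac3{100})\gamma L/\ell$ pushes, out of a total of at least $\frac{99}{100}\gamma L/\ell$. This is fewer than half.
\end{proof}

\begin{proof}[Proof of Main Theorem]
Part 2 is Corollary~\ref{cor:FA}. For Part 1, suppose $N\leq\exp(cL^{2/5})$.

Fix two disjoint locations for subwords of length $D$ in the cyclic words of $R$. The law of a relator is invariant under rotation. So if the locations lie in the same relator, we may assume that one of them is a prefix and the other comes later. Whether or not they lie in the same relator, the second subword equals the first or its inverse with probability at most $2\cdot\frac32q^{-D}$. Thus $R$ fails to be $D$-sparse with probability at most $3N^2L^2q^{-D}$.

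By Lemma~\ref{lem:tripod}, the probability that some relator has no $D$-tripod is at most $N\exp(-c_3L^{2/5})$. Since $D\geq L^{2/5}/100$ for large $L$, both probabilities tend to $0$ if $c<\min(c_3,\frac1{200}\log q)$. Corollary~\ref{cor:split} now gives the splitting.
\end{proof}

\end{document}
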